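\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem*{mainthm}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\newtheorem{example}[thm]{Example}
\newtheorem*{remnono}{Remark}

\newcommand{\glN}{\mathfrak{gl}_N}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Red}{\mathcal{N}}
\newcommand{\Disk}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathrm{D}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\wt}[1]{\lVert #1\rVert}
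\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Categorified Turaev--Viro invariants from foam evaluation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a finiteness theorem for the 3-dimensional skein theory of $\glN$-foams, for every $N$. The blob homology of foams in a compact irreducible atoroidal 3-manifold with non-empty boundary is finite-dimensional in each quantum degree, for every boundary web and every homology class. Its graded Euler characteristic is the Turaev--Viro state sum of $U_q(\glN)$ at generic $q$, which therefore converges and is a topological invariant. The proof resolves 2-handles by categorified clasps and bounds their degrees by hyperbolic angle structures.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
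\tableofcontents

\section{Introduction}

The Turaev--Viro state sum \cite{TV} turns a quantum group at a root of unity into an invariant of 3-manifolds. Link homology categorifies quantum groups at \emph{generic} $q$. There the simple objects are infinite in number and the state sum is an infinite series. A categorification of this series should be the state space that a 4-dimensional topological quantum field theory assigns to a 3-manifold. Such a space has an Euler characteristic only if it is finite-dimensional in each degree, and no formal argument guarantees this.

\subsection{Foams and skein theory}
Goertz--Marino--Wedrich \cite{GMW} build a monoidal 2-category of $\glN$-foams from the closed foam evaluation of Robert--Wagner \cite{RW}. They show that it has the duality structures needed for skein theory in oriented 3-manifolds, and they propose it as input for topological quantum field theories.

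For an oriented 3-manifold $M$ with a web $w\subset\partial M$, the \emph{foam skein module} is spanned by the foams in $M$ bounding $w$, modulo the relations that hold in balls. It is the zeroth homology of the blob complex of Morrison--Walker \cite{MW}. We call the full homology of that complex \emph{foam skein homology}. It splits as a sum of spaces $\HH^N(M,w;\alpha)$, indexed by the homology class $\alpha\in H_2(M,w)$ of a foam. Each carries a homological and a quantum grading, and is a topological invariant by construction.

\subsection{Finiteness and decategorification}
The foam 2-category is neither finite nor semisimple, and the blob complex is very large. Our main result says that its homology is nevertheless small, and identifies the Euler characteristic.

\begin{mainthm}
Let $N\geq 2$. Let $M$ be a compact, connected, oriented, irreducible 3-manifold whose fundamental group has no subgroup $\Z^2$. Suppose that $\partial M$ is non-empty and that all its components have genus at least two. Let $w\subset \partial M$ be a $\glN$-web and let $\alpha\in H_2(M,w)$ have boundary $[w]$.
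\begin{enumerate}
\item In each quantum degree, $\HH^N(M,w;\alpha)$ has finite total dimension over $\C$, and it vanishes in all sufficiently low quantum degrees. In particular, the same holds for the foam skein module in the class $\alpha$.
\item $M$ admits a positive presentation by an ideal triangulation $\T$ (Definition~\ref{def:presentation}). For every such presentation, the generic Turaev--Viro state sum of $U_q(\glN)$ converges in $\Z((q))$, and
\[
\TV_N(\T,w;\alpha)=\sum_{i,j}(-1)^iq^j\dim \HH^N_{i,j}(M,w;\alpha).
\]
In particular, the sum does not depend on the presentation.
\item There is a constant $\varepsilon>0$, depending on $M$ but not on $N$, such that in quantum degrees below $\varepsilon(N-1)$ the space $\HH^N(M,\emptyset;0)$ is one-dimensional, spanned by the empty foam.
\end{enumerate}
\end{mainthm}

The hypotheses hold for all compact hyperbolic manifolds with non-empty totally geodesic boundary. They also hold for handlebodies of genus at least two and for thickened closed surfaces of genus at least two. The last case says that the dg category which foam skein theory assigns to such a surface has degreewise finite-dimensional cohomology in its morphism complexes, in each homology class.

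\begin{remnono}[On earlier work]
For Bar-Natan's cobordisms, which correspond to $N=2$, Asaeda--Frohman \cite{AF} and Kaiser \cite{Kai} reduce skein modules to incompressible surfaces. Hogancamp--Rose--Wedrich \cite{HRW} construct, also for $N=2$, dg categories for surfaces with boundary and relate them to Turaev--Viro theory. Goertz \cite{Goe} studies the extension of surface skein theories to dimension four. The reduction to incompressible surfaces uses neck cutting, which gives no evident control over foams with seams and vertices. We are not aware of an earlier finiteness theorem of the above kind for $N\geq 3$, even for the skein modules.

On the decategorified side, Frohman--Kania-Bartoszy\'nska \cite{FKB} organize the generic $\mathfrak{sl}_2$ state sum by normal surfaces, and Garoufalidis--van der Veen \cite{GV} identify their invariant with the 3D index. The idea of deriving convergence of such sums from angle structures comes from the theory of the 3D index, see \cite{GHRS}. In dimension four, the chain-level refinement of the skein lasagna modules of \cite{MWW} is discussed conjecturally in \cite{Wed} and approximated in \cite{RSWWZ}.
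\end{remnono}

\begin{remnono}[On what is not proved]
Some hypothesis on tori is needed, since already for Bar-Natan's theory parallel copies of an incompressible torus give infinite families in degree zero \cite{AF}. We do not treat manifolds with torus boundary, where one would have to divide by the peripheral foams. Nor do we treat closed manifolds: our method handles 1- and 2-handles, but not 3-handles.
\end{remnono}

\subsection{Approach}
Three ingredients enter.
\begin{enumerate}
\item \emph{Positivity on disks.} The indecomposable summands of webs in a disk form a canonical basis, so the morphisms between them have non-negative degree. We recall this in \S\ref{sec:foams}. In \S\ref{sec:proj} we deduce that positivity survives when two webs are glued through a categorified clasp.
\item \emph{A resolution of 2-handles.} In \S\ref{sec:handles} we resolve a 2-handle by closed-up clasps, one for each dominant weight $\lambda$. The multiplicity spaces categorify $\dim_qV_\lambda$ and satisfy the same lower degree bound.
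\item \emph{Hyperbolic geometry.} For an ideal triangulation, the first two steps bound the degree of each coloring by a piecewise linear function $\Phi$, which does not depend on $N$. On the edge weights of a normal surface, $\Phi$ is minus the Euler characteristic. In \S\ref{sec:tri} we use Kojima's polyhedral decomposition to make $\Phi$ positive.
\end{enumerate}

\section{Foam skein homology}\label{sec:foams}

We fix $N\geq 2$ and work over $\C$. The symbol $\{k\}$ raises the quantum degree by $k$. For $f=\sum f_kq^k\in\N[q^{\pm1}]$ we write $X^{\oplus f}=\bigoplus_k X\{k\}^{\oplus f_k}$. We write $\Hom$ for the full graded space of morphisms; isomorphisms have degree zero.

\subsection{Webs and state spaces}
Webs and foams are those of \cite{RW,GMW}, with labels in $\{1,\dots,N\}$, embedded in oriented surfaces and 3-manifolds. We use the closed foam evaluation with all equivariant parameters set to zero. The \emph{state space} $\F(w)$ of a web $w\subset S^2$ is spanned by the foams in $B^3$ bounding $w$, modulo the combinations that pair to zero with every foam in the complementary ball. It is finite-dimensional, and its graded dimension is the evaluation $\langle w\rangle\in\N[q^{\pm1}]$ of the web \cite{RW}.

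The boundary of a web is a sequence $a$ of oriented points with labels $k_1,\dots,k_r$. Its \emph{weight} is
\[
\wt{a}=\textstyle\sum_i k_i(N-k_i).
\]
The webs in a disk with boundary $c$ form a graded category with
\begin{equation}\label{eq:hom}
\Hom(u,v)=\F(\bar u\cup v)\{\wt{c}/2\},
\end{equation}
where $\bar u$ is the mirror web with reversed orientation. Let $\K(c)$ be its closure under shifts, finite direct sums and summands.

If $c$ is split into a source $y$ and a target $x$, we write $\K(y,x)$. These are the completed hom-categories of the 2-category of \cite{GMW}. We denote their composition by juxtaposition, and write $U^\dagger\in\K(x,y)$ for the mirror of $U\in\K(y,x)$. Cutting one closed web in two ways gives isomorphisms
\begin{equation}\label{eq:adj}
\Hom(X,UYV)\cong\Hom(U^\dagger XV^\dagger,Y)
\end{equation}
up to a shift determined by \eqref{eq:hom}, natural in $X$ and $Y$.

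Over $\Q(q)$, and up to sign conventions, webs present the category of $U_q(\glN)$-modules $V_a$ that are tensor products of exterior powers and their duals \cite{CKM}. For a dominant weight $\lambda\in\Z^N$ put
\[
|\lambda|=\textstyle\sum_i\lambda_i,\qquad \wt{\lambda}=\sum_{i<j}(\lambda_i-\lambda_j).
\]
The highest weight $\lambda_a$ of $V_a$ has multiplicity one and satisfies $\wt{\lambda_a}=\wt{a}$. Every other constituent $V_\mu$ has $|\mu|=|\lambda_a|$ and $\wt{\mu}<\wt{a}$. The projection $p_a\in\End(V_a)$ onto $V_{\lambda_a}$ is the \emph{clasp}. For each $\lambda$ we fix a sequence $a_\lambda$ with highest weight $\lambda$, taking $a_0=\emptyset$. Only finitely many $\lambda$ have given values of $|\lambda|$ and $\wt{\lambda}$.

\subsection{Positivity}
The following known result is the only place where characteristic zero is needed.

\begin{thm}\label{thm:pos}
The category $\K(c)$ is Krull--Schmidt. There is a finite set $\Irr(c)$ of representatives for its indecomposable objects up to shift, called \emph{normalized}, such that:
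\begin{enumerate}
\item For $L,L'\in\Irr(c)$, the space $\Hom(L,L')$ is non-negatively graded. Its degree zero part is $\C$ if $L=L'$, and zero otherwise.
\item The split Grothendieck group $K_0(\K(y,x))\otimes\Q(q)$ is identified with $\Hom(V_y,V_x)$, by sending the class of a web to that web.
\item The classes $[L]$ are fixed by the bar involution, which inverts $q$ and fixes all webs.
\end{enumerate}
\end{thm}

This is due to Mackaay--Yonezawa \cite{MY} and Mackaay \cite{Mac} for matrix factorizations. We recall why it holds in the present model. Edges labeled $N$ are invertible, so all boundary points may be given the same orientation at the cost of adding such edges. Every web then becomes isomorphic to a ladder. Ladders form a 2-representation of a categorified quantum $\mathfrak{gl}_m$ by \cite{QR}, whose relations hold for the evaluation of \cite{RW}. It is generated by a highest weight object with endomorphism algebra $\C$. By \cite{Rou,KK} it consists of the projective modules over cyclotomic KLR algebras. By \cite{BK} the indecomposables categorify the canonical basis, which is bar invariant and almost orthonormal.

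An indecomposable object is normalized exactly when its class is bar invariant. Hence mirrors of normalized objects are normalized, and so are the identity webs $\id_a$. A composite of normalized objects has a bar invariant class.

\subsection{Blob complexes}
Foams form a system of fields in the sense of \cite{MW}. As local relations we take the kernels of the maps to the spaces $\F(w)$. Let $\B(M,w)$ be the resulting blob complex. A foam, weighted by its labels, is a 2-chain, and local relations preserve its class. So $\B(M,w)=\bigoplus_\alpha \B(M,w;\alpha)$, and we define
\[
\HH^N(M,w;\alpha)=H_*(\B(M,w;\alpha)).
\]

For a surface $Y$ with boundary condition $c$, the complexes $\B(Y\times I,\bar u\cup v)\{\wt{c}/2\}$ form an $A_\infty$-category $\B(Y,c)$. Its objects are the webs in $Y$, and isotopic webs are isomorphic. The blob complex of a 3-manifold is a module over the categories of any disjoint subsurfaces of its boundary. We replace these structures by quasi-isomorphic dg structures, and write $\int$ for derived coends.

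\begin{thm}[{Morrison--Walker \cite{MW}}]\label{thm:MW}\leavevmode
\begin{enumerate}
\item The blob complex of a ball is quasi-isomorphic to its state space. In particular, for a disk, $\B(D^2,c)$ is Morita equivalent to $\K(c)$.
\item Suppose $X'$ is obtained from $X$ by gluing two disjoint copies of a surface $Y$ in $\partial X$, and that $\partial Y$ meets the boundary web $w$ in $c$. Then
\[
\B(X',w)\simeq\Big(\int^{u\in\B(Y,c)}\B(X,w\cup u\cup\bar u)\Big)\{\wt{c}/2\},
\]
compatibly with the actions of subsurfaces disjoint from the gluing.
\end{enumerate}
\end{thm}

The shift appears because the product foam on a web with boundary $c$ has degree $-\wt{c}/2$.

\begin{definition}
A complex of graded vector spaces has \emph{order $\geq s$} if its homology vanishes in quantum degrees below $s$. It is \emph{tame} if it has order $\geq s$ for some $s$ and its homology has finite total dimension in each quantum degree. A tame complex has an Euler characteristic $\chi\in\Z((q))$.

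An object of a derived category is \emph{built from} a family of objects if it is the homotopy colimit of a continuous well-ordered sequence, starting at $0$, whose successive cones are the members of the family.
\end{definition}

Suppose a complex is built from tame complexes, of which only finitely many fail to have order $\geq s$, for each $s$. Then it is tame, and $\chi$ is additive.

\begin{lemma}\label{lem:coend}
Let $\mathcal M$ be a dg bimodule over $\K(c)$ such that $\mathcal M(L,L')$ is tame of order $\geq s$ for all $L,L'\in\Irr(c)$. Then $\int\mathcal M$ is tame of order $\geq s$. In quantum degree $s$ it is quasi-isomorphic to $\bigoplus_L\mathcal M(L,L)$. Moreover
\[
\chi\big(\textstyle\int\mathcal M\big)=\tr\big(\chi(\mathcal M)\,G^{-1}\big),\qquad G_{L,L'}=\dim_q\Hom(L,L').
\]
If all $\mathcal M(L,L')$ are acyclic, then so is $\int\mathcal M$.
\end{lemma}

\begin{proof}
The algebra $\Lambda=\End(\bigoplus_L L)$ is finite-dimensional and non-negatively graded, and $\Lambda_0$ is a product of copies of $\C$. So the coend is computed by the normalized Hochschild complex relative to $\Lambda_0$. Its $k$-th layer is $\mathcal M\otimes_{\Lambda_0^e}\Lambda_{>0}^{\otimes_{\Lambda_0}k}$, which is tame of order $\geq s+k$. The formula follows from $\sum_k(-1)^k(G-1)^k=G^{-1}$.
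\end{proof}

\section{Categorified clasps}\label{sec:proj}

Let $\D(c)$ be the derived category of dg modules over $\K(c)$. It contains the complexes of objects of $\K(c)$. Gluing of webs extends to exact operations that preserve direct sums. Let $\D^{\geq s}(c)$ be the smallest subcategory that contains $L\{k\}$ for all $L\in\Irr(c)$ and $k\geq s$, and is closed under homological shifts, cones and direct sums.

\subsection{Gluing fixed webs}

\begin{lemma}\label{lem:fixed}\leavevmode
\begin{enumerate}
\item If $X\in\D^{\geq s}(c)$, and $Y$ lies in $\D^{\geq t}$ of the complementary disk, then $\F(X\cup Y)$ has order $\geq s+t-\wt{c}/2$.
\item For every web $u\colon y\to x$ there is a constant $C$ such that $u\,\D^{\geq s}(z,y)\subset\D^{\geq s-C}(z,x)$ for all $z$ and $s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both claims can be checked on normalized objects, and then (1) is Theorem~\ref{thm:pos}(1).

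For (2), write $u$ as a composite of cups, caps, splits and merges, placed next to identity strands. After moving the identity strands into $z$, it suffices to treat a single cup or split $g\colon y\to x$ and its mirror. Put $d=(\wt{x}-\wt{y})/2$. Then $g^\dagger g\cong\id_y^{\oplus f}$ for a quantum binomial coefficient $f$ with $q^df\in1+q\N[q]$. For normalized $L$ this gives
\[
\End(gL)\cong\End(L)^{\oplus q^df},
\]
whose degree zero part is $\C$. So $gL$ is indecomposable, and it is normalized by bar invariance.

For normalized $L,L'$ it follows that $\Hom(L',g^\dagger L)\cong\Hom(gL',L)\{-d\}$ lies in degrees $\geq-d$. Hence every summand $L'\{k\}$ of $g^\dagger L$ has $k\geq-d$.
\end{proof}

\subsection{Localization}

\begin{definition}
Let $\Red_s(y,x)\subset\K(y,x)$ consist of the sums of shifted summands of composites $y\to b\to x$ with $\wt{b}<s$. Let $\loc_s$ be the Bousfield localization of $\D(y,x)$ that kills $\Red_s$. Thus $X\to\loc_sX$ is characterized by two properties: its fiber lies in the localizing subcategory generated by $\Red_s$, and $\Hom(R,\loc_sX)\simeq0$ for all $R\in\Red_s$. The \emph{categorified clasp} on $a$ is
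\[
P_a=\loc_{\wt{a}}(\id_a).
\]
\end{definition}

Categorified clasps go back to Cooper--Krushkal \cite{CK} and Rozansky \cite{Roz}, and to Cautis \cite{Cau} in higher rank. The viewpoint of localization is that of Hogancamp \cite{Hog}.

\begin{lemma}\label{lem:model}
Let $L\notin\Red_s$ be normalized. Then $\loc_sL$ is represented by a complex
\[
\cdots\to R_2\to R_1\to L,
\]
where $R_i$ is a finite sum of objects $L'\{k\}$ with $L'\in\Red_s$ normalized and $k\geq i$. In particular $\loc_sL\in\D^{\geq0}$, and $\Hom(L,\loc_sL)$ is tame of order $\geq0$ with degree zero part $\C$.
\end{lemma}

\begin{proof}
Let $R$ be the sum of the normalized objects in $\Red_s$. By Theorem~\ref{thm:pos}, $\End(R)$ is non-negatively graded with semisimple degree zero part, and the module $\Hom(R,L)$ lies in positive degrees. The $i$-th term of its minimal projective resolution, counting from $i=1$, is therefore generated in degrees $\geq i$. This resolution is $\Hom(R,R_\bullet)$ for a complex $R_\bullet$ as claimed.
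\end{proof}

\begin{lemma}\label{lem:UPV}
For $U\in\K(a,x)$ and $V\in\K(y,a)$ we have $UP_aV\simeq\loc_{\wt{a}}(UV)$. In particular, composing with $P_a$ on either side kills $\Red_{\wt{a}}$ and preserves $\D^{\geq s}$.
\end{lemma}

\begin{proof}
The subcategories $\Red_{\wt a}$ are closed under composition with arbitrary objects. So the fiber of $UV\to UP_aV$ is generated by $\Red_{\wt a}$. By \eqref{eq:adj}, $\Hom(R,UP_aV)$ is a shift of $\Hom(U^\dagger RV^\dagger,P_a)$, which is acyclic for $R\in\Red_{\wt a}$. For the last claim, take $U$ or $V$ to be the identity and use Lemma~\ref{lem:model}.
\end{proof}

Let $I_s(y,x)\subset\Hom(V_y,V_x)$ consist of the maps that factor through a sum of modules $V_\mu$ with $\wt{\mu}<s$. Since $V_\mu$ is a summand of $V_{a_\mu}$ and webs span all morphism spaces,
\begin{equation}\label{eq:span}
I_s(y,x)\subset\operatorname{span}\{[R] : R\in\Red_s(y,x)\}.
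\end{equation}

\begin{lemma}\label{lem:unique}
Every normalized object of $\K(a,a)$ other than $\id_a$ lies in $\Red_{\wt{a}}$.
\end{lemma}

\begin{proof}
The subspace $I_{\wt a}(a,a)$ has codimension one. By \eqref{eq:span}, at most one normalized object lies outside $\Red_{\wt a}$. If $\id_a$ lies in $\Red_{\wt a}$, then so does every object.
\end{proof}

\subsection{Composition through a clasp}
A composite of normalized objects usually has summands with large negative shifts. The next result says that a clasp removes all of them. It is a categorical form of the compatibility of canonical bases with isotypic filtrations \cite[Chapter 27]{Lus}.

\begin{prop}\label{prop:comp}
Let $U\in\K(a,x)$ and $V\in\K(y,a)$ be normalized and not in $\Red_{\wt a}$. Then $UV\cong L\oplus R$, where $L$ is normalized and not in $\Red_{\wt a}$, and $R\in\Red_{\wt a}$. Consequently
\[
\D^{\geq s}(a,x)\;P_a\;\D^{\geq t}(y,a)\subset\D^{\geq s+t}(y,x).
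\]
\end{prop}

\begin{proof}
Since $U\notin\Red_{\wt a}$, also $\id_a\notin\Red_{\wt a}$. So $E=\Hom(\id_a,P_a)$ is tame of order $\geq0$ with degree zero part $\C$. By Lemma~\ref{lem:unique} there are $f,g\in\N[q^{\pm1}]$ with
\[
U^\dagger U\cong\id_a^{\oplus f}\oplus R',\qquad VV^\dagger\cong\id_a^{\oplus g}\oplus R'',\qquad R',R''\in\Red_{\wt a}.
\]
Put $\tilde f=q^{(\wt x-\wt a)/2}f$ and $\tilde g=q^{(\wt y-\wt a)/2}g$. The clasp kills $R'$ and $R''$. Hence \eqref{eq:hom} gives
\[
\Hom(U,UP_a)\simeq E^{\oplus\tilde f},\quad
\Hom(V,P_aV)\simeq E^{\oplus\tilde g},\quad
\Hom(UV,UP_aV)\simeq E^{\oplus\tilde f\tilde g}.
\]
By Lemmas~\ref{lem:model} and~\ref{lem:UPV}, the first two complexes have order $\geq0$ and one-dimensional degree zero part. So $\tilde f,\tilde g\in1+q\N[q]$, and the third complex also has one-dimensional degree zero part.

Now write $UV\cong\bigoplus_{r=1}^m L_r\{k_r\}\oplus R$, with $R\in\Red_{\wt a}$ and with $L_r\notin\Red_{\wt a}$ normalized. By Lemma~\ref{lem:UPV},
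\[
\Hom(UV,UP_aV)\simeq\bigoplus_{r,r'}\Hom(L_r,\loc_{\wt a}L_{r'})\{k_{r'}-k_r\}.
\]
Each diagonal term contributes $\C$ in degree zero, and the sum is non-zero. So $m=1$. Bar invariance of $[U][V]$ then forces $k_1=0$.

The inclusion can be checked on normalized $U$ and $V$. There $UP_aV$ is either zero or $\loc_{\wt a}L$, and Lemma~\ref{lem:model} applies.
\end{proof}

\begin{cor}\label{cor:K0}
The inclusion \eqref{eq:span} is an equality. In particular $\id_a\notin\Red_{\wt a}$. The class of $P_a$ in $\End(V_a)\otimes\Q((q))$ is the clasp $p_a$.
\end{cor}

\begin{proof}
We use induction on $s$, starting from $\Red_0=0$. A normalized $L\in\Red_{s+1}\setminus\Red_s$ is a shifted summand of a composite $UV$ of normalized objects through some $a$ with $\wt a=s$. Neither factor lies in $\Red_s$. By Proposition~\ref{prop:comp}, $[L]=[U][V]-[R]$ with $R\in\Red_s$, and this lies in $I_{s+1}$.

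The class of $P_a$ converges by Lemma~\ref{lem:model}. It is congruent to the identity modulo $I_{\wt a}$, and it annihilates $I_{\wt a}$ by Lemma~\ref{lem:UPV}. These two properties characterize $p_a$.
\end{proof}

\section{A resolution of 2-handles}\label{sec:handles}

Let $\A$ be the category $\B(S^1\times I,\emptyset)$ of the annulus. It is a version of the derived horizontal trace of \cite{GHW}. It splits into blocks according to the \emph{flux} of a web, which is its class in $H_1(S^1\times I)=\Z$. We work in the derived category of right $\A$-modules and identify webs with representable modules.

A 2-handle is attached along an annulus. By Theorem~\ref{thm:MW}, attaching it amounts to tensoring over $\A$ with the module
\[
\Disk(u)=\B(D^2\times I,u)\simeq\F(u).
\]

\subsection{Closed-up clasps}
Placing a disk in the annulus and joining its ends by parallel strands gives a functor $v\mapsto[v]$ from $\D(a,a)$ to $\A$-modules. We write $[a]=[\id_a]$ and
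\[
\nabla_\lambda=[P_{a_\lambda}].
\]
This module lies in the block of flux $|\lambda|$. Let $\A_{<s}$ be the thick subcategory generated by the shifts of the $[a_\mu]$ with $\wt\mu<s$.

\begin{lemma}\label{lem:gen}
If $v\in\K(b,b)$ and $\wt b\leq s$, then $[v]\in\A_{<s+1}$. If $v\in\Red_s(b,b)$, for any $b$, then $[v]\in\A_{<s}$. In particular, the objects $[a_\lambda]$ generate $\A$.
\end{lemma}

\begin{proof}
For composable webs, $[XY]\cong[YX]$ by an isotopy. So the second claim for $s$ follows from the first claim for $s-1$. We prove the first by induction on $s$.

By Lemma~\ref{lem:unique}, only $v=\id_b$ with $\wt b=s$ needs an argument. Let $\lambda=\lambda_b$. Choose webs $X\colon a_\lambda\to b$ and $Y\colon b\to a_\lambda$ such that $XY$ is non-zero on $V_\lambda$. By Corollary~\ref{cor:K0}, $XY\notin\Red_s$, so a shift of $\id_b$ is a summand of $XY$. Hence a shift of $[b]$ is a summand of $[YX]$. By Lemma~\ref{lem:unique} again, $[YX]$ is a sum of shifts of $[a_\lambda]$ and an object of $\A_{<s}$.

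Finally, every annular web is a closure.
\end{proof}

\begin{lemma}\label{lem:nabla}
The complex $\nabla_\lambda([a_\mu])$ is tame of order $\geq0$, and its Euler characteristic is the multiplicity of $V_\lambda$ in $V_{a_\mu}$. It is acyclic if $\wt\mu\leq\wt\lambda$ and $\mu\neq\lambda$. For $\mu=\lambda$, its degree zero part is $\C$.
\end{lemma}

\begin{proof}
Write $a=a_\lambda$ and $b=a_\mu$. Cut the thickened annulus along a meridian disk. Theorem~\ref{thm:MW} gives
\[
\nabla_\lambda([b])\simeq\int^{u\in\K(b,a)}\Hom(u,P_au).
\]
For normalized $L,L'$, the complex $\Hom(L,P_aL')$ is tame of order $\geq0$, by Lemmas~\ref{lem:model} and~\ref{lem:UPV}. So Lemma~\ref{lem:coend} applies. The Euler characteristic is the trace of $p_a$ acting on $\Hom(V_b,V_a)$, which is the stated multiplicity.

If $\wt\mu\leq\wt\lambda$ and $\mu\neq\lambda$, then $\Hom(V_b,V_a)=I_{\wt a}(b,a)$. By \eqref{eq:span}, every object of $\K(b,a)$ lies in $\Red_{\wt a}$ and is killed by $P_a$.

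If $\mu=\lambda$, then $\id_a$ is the only normalized object not killed by $P_a$, and it contributes $\C$ in degree zero.
\end{proof}

\subsection{The resolution}

\begin{thm}\label{thm:handle}
Each block of $\Disk$ is built from shifts of the modules $\nabla_\lambda$ in that block. The shifts with which $\nabla_\lambda$ occurs form a tame bigraded vector space $T_\lambda$ of order $\geq-\wt\lambda$, and $\chi(T_\lambda)=\dim_qV_\lambda$.
\end{thm}

\begin{proof}
We work in one block. We construct maps $\Disk=\Disk_0\to\Disk_1\to\cdots$ such that $\Disk_s$ vanishes on $\A_{<s}$, and such that the fiber of $\Disk_s\to\Disk_{s+1}$ is built from the shifts of $\nabla_\lambda$ recorded by $T_\lambda$, for $\wt\lambda=s$.

Suppose $\Disk_s$ has been constructed. Let $\wt\lambda=s$ and $a=a_\lambda$. The web $[a]$ is a union of circles, so $\Disk([a])$ is finite-dimensional of order $\geq-s$. The fiber of $\Disk([a])\to\Disk_s([a])$ is built from the finitely many complexes $T_\mu\otimes\nabla_\mu([a])$ with $\wt\mu<s$. These are tame of order $\geq-s$, by induction and Lemma~\ref{lem:nabla}. Hence $\Disk_s([a])$ is tame of order $\geq-s$.

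By Lemma~\ref{lem:gen}, the fiber of $[a]\to\nabla_\lambda$ lies in the localizing subcategory generated by $\A_{<s}$. Therefore
\begin{equation}\label{eq:yoneda}
\Hom(\nabla_\lambda,X)\simeq X([a])\quad\text{for every module $X$ that vanishes on $\A_{<s}$.}
\end{equation}
This applies to $X=\nabla_\lambda$ by Lemma~\ref{lem:nabla}. So the identity of $\nabla_\lambda$ spans the degree zero part of $\nabla_\lambda([a])$.

Let $j$ be the lowest quantum degree in which $\Disk_s([a])$ has homology. By \eqref{eq:yoneda}, a basis of that homology defines a map from a finite sum of shifts of $\nabla_\lambda$ to $\Disk_s$. At $[a]$, this map is a quasi-isomorphism in quantum degrees $\leq j$. Its cone still vanishes on $\A_{<s}$, and its value at $[a]$ is tame of order $\geq j+1$.

Repeat this step and pass to the homotopy colimit. The result vanishes on $[a]$, and the shifts that were used form a tame space $T_\lambda$ of order $\geq-s$. By Lemma~\ref{lem:nabla}, the values at the other $[a_\mu]$ with $\wt\mu=s$ are unchanged. Treating the finitely many such weights in turn produces $\Disk_{s+1}$.

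The homotopy colimit of the $\Disk_s$ vanishes on all $[a_\lambda]$, so it is zero by Lemma~\ref{lem:gen}. Thus $\Disk$ is the homotopy colimit of the fibers of $\Disk\to\Disk_s$, which proves the first claims.

Evaluating at $[a_\lambda]$ and taking Euler characteristics gives
\[
\dim_qV_{a_\lambda}=\sum_\mu[V_{a_\lambda}:V_\mu]\,\chi(T_\mu).
\]
This system is unitriangular, so $\chi(T_\mu)=\dim_qV_\mu$.
\end{proof}

\section{Ideal triangulations}\label{sec:tri}

\subsection{Presentations and the state sum}

\begin{definition}\label{def:presentation}
A \emph{presentation} $\T$ of $M$ consists of:
\begin{itemize}
\item an ideal triangulation of a compact oriented 3-manifold $M^+$, that is, a gluing of truncated tetrahedra along all their hexagonal faces;
\item a partition of its edges into \emph{filled} and \emph{drilled} edges;
\item an identification of $M$ with the complement in $M^+$ of open regular neighborhoods of the drilled edges.
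\end{itemize}
Let $x=(x_e)$ be a vector of real edge weights. For a tetrahedron $t$, let $s_t(x)$ be the largest of the three sums $x_e+x_{e'}$ over pairs of opposite edges of $t$. Put
\[
\Phi(x)=\tfrac12\sum_ts_t(x)-\sum_ex_e.
\]
Let $\Omega$ be the cone of vectors $x\geq0$ that vanish on the drilled edges and satisfy the three triangle inequalities in every face. The presentation is \emph{positive} if $\Phi>0$ on $\Omega\setminus\{0\}$.
\end{definition}

\begin{example}
If no edge is drilled, the normal surface parallel to $\partial M$ has $x_e=2$ for all $e$, and $\Phi(x)=-\chi(\partial M)$. If there are $g\geq 2$ tetrahedra and a single, filled edge, then $\Phi(x)=(g-1)x$.
\end{example}

\begin{construction}
Removing neighborhoods of all edges leaves a handlebody $H$, with an annulus $A_e\subset\partial H$ for each edge $e$. We recover $M$ by attaching 2-handles along the $A_e$ with $e$ filled. The faces cut $H$ into balls $B_t$. Each sphere $\partial B_t$ is tiled by four \emph{face disks}, six \emph{rectangles} from the annuli, and four \emph{vertex disks}.

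We isotope $w$ off the 2-handles and make it transverse to the faces. We arrange that it meets each drilled annulus in arcs that are parallel to the edge and lie inside rectangles.

Orient the filled edges. The class $\alpha$ has an intersection number $\alpha_e$ with each of them. These numbers determine $\alpha$, because $H_2(H)=0$. A \emph{coloring} $\lambda=(\lambda_e)$ consists of dominant weights with $|\lambda_e|=\alpha_e$ on the filled edges and $\lambda_e=0$ on the drilled ones. We write $x(\lambda)=(\wt{\lambda_e})_e$.

Given a coloring, run the strands $a_{\lambda_e}$ around each annulus $A_e$ and put a clasp in each rectangle. In the two copies of each face, insert a basis of webs and its dual basis for the evaluation pairing. Evaluate the resulting networks on all $\partial B_t$, multiply, and sum over the bases. Call the result $Z_\lambda\in\Q(q)$; it is the usual contraction of $6j$-symbols. The \emph{generic Turaev--Viro state sum} is the series
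\[
\TV_N(\T,w;\alpha)=\sum_\lambda Z_\lambda\prod_e\dim_qV_{\lambda_e},
\]
with each term expanded in $\Q((q))$.
\end{construction}

\subsection{The degree estimate}

\begin{prop}\label{prop:estimate}
For any presentation, $\B(M,w;\alpha)$ is built from shifts of complexes $K_\lambda$, indexed by the colorings, where the shifts of $K_\lambda$ are recorded by $\bigotimes_eT_{\lambda_e}$. There is a constant $C$ independent of $\lambda$, with $C=0$ if $w=\emptyset$, such that:
\begin{enumerate}
\item The complex $K_\lambda\otimes\bigotimes_eT_{\lambda_e}$ is tame of order $\geq\Phi(x(\lambda))-C$.
\item Its Euler characteristic is $Z_\lambda\prod_e\dim_qV_{\lambda_e}$.
\item It is acyclic unless $x(\lambda)$ satisfies all triangle inequalities up to an error of at most $C$.
\end{enumerate}
\end{prop}

\begin{proof}
Apply Theorem~\ref{thm:MW} to the annuli of the filled edges. The class $\alpha$ selects the blocks of flux $\alpha_e$. Theorem~\ref{thm:handle} then gives the first claim, with
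\[
K_\lambda=\B\Big(H,\;w\cup\bigcup_e\nabla_{\lambda_e}\Big).
\]
Write $x=x(\lambda)$. By Lemma~\ref{lem:UPV}, the clasp $P_a$ kills the fiber of $\id_a\to P_a$. So we may replace the single clasp on $A_e$ by one clasp in every rectangle of $A_e$. For drilled edges the clasp is the empty web.

Next apply Theorem~\ref{thm:MW} to the faces. Then $K_\lambda$ is a coend, over the categories $\K(c_f)$ of the faces, of a tensor product of complexes $\F(\partial B_t)$. It is shifted by
\begin{equation}\label{eq:faceshift}
\sum_f\tfrac12\wt{c_f}\;\geq\;\tfrac12\sum_t\sum_{e\subset t}x_e.
\end{equation}
Equality holds if $w=\emptyset$, and edges are counted with multiplicity. By Lemma~\ref{lem:coend}, it suffices to study $\F(\partial B_t)$ when the four face disks carry normalized objects $L_1,\dots,L_4$.

These complexes are tame by Lemma~\ref{lem:model}. By Corollary~\ref{cor:K0}, their Euler characteristics are the evaluations of the networks with clasps. For each face, the shift $q^{\wt{c_f}/2}$ times the matrix $G^{-1}$ of Lemma~\ref{lem:coend} is the inverse of the evaluation pairing, by \eqref{eq:hom}. So $\chi(K_\lambda)=Z_\lambda$, and (2) follows from Theorem~\ref{thm:handle}.

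Suppose a face $f$ has edges $e_1,e_2,e_3$ with $x_{e_1}>x_{e_2}+x_{e_3}+\wt{w\cap\partial f}$. Every object of $\K(c_f)$ is a morphism from the points of $e_1$ to the remaining points, which have smaller weight. It is therefore killed by the adjacent clasp on $e_1$. This proves (3).

It remains to bound the order of $\F(\partial B_t)$. Below, $C$ denotes a constant that depends only on $\T$, $w$ and $N$, may grow from line to line, and vanishes if $w=\emptyset$. First push any arcs of $w$ in a drilled rectangle into an adjacent face disk. By Lemma~\ref{lem:fixed}(2), the objects $L_i$ then lie in $\D^{\geq-C}$.

Choose opposite edges $e,e'$ of $t$ with $x_e+x_{e'}=s_t(x)$. The two faces at $e$, together with the rectangle of $e$, form a disk $\delta$. The other two faces, together with the rectangle of $e'$, form a disk $\delta'$. By Proposition~\ref{prop:comp}, the complexes in $\delta$ and $\delta'$ both lie in $\D^{\geq-C}$.

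Now enlarge $\delta$ by the other four rectangles, and then by the four vertex disks. Each is attached along an interval of the boundary. The clasps preserve the bound by Lemma~\ref{lem:UPV}. The pieces of $w$ change it by a constant, by Lemma~\ref{lem:fixed}(2).

The enlarged disk is the complement of $\delta'$. Its boundary meets the strands of the four edges other than $e$ and $e'$, and a fixed set of points of $w$. By Lemma~\ref{lem:fixed}(1), $\F(\partial B_t)$ has order at least
\[
-\tfrac12\Big(\sum_{e''\subset t}x_{e''}-s_t(x)\Big)-C.
\]
Add these bounds over all $t$. Then add the shift \eqref{eq:faceshift} and the bounds $-x_e$ for the spaces $T_{\lambda_e}$. The total is $\Phi(x)-C$.
\end{proof}

\subsection{Positive presentations}

\begin{prop}\label{prop:positive}
Every manifold $M$ as in the Main Theorem has a positive presentation.
\end{prop}

\begin{proof}
\emph{Step 1: an orbifold with geodesic boundary.}
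If $M$ is hyperbolic with totally geodesic boundary, put $O=M$. In general, $M$ is hyperbolizable by Thurston's theorem for Haken manifolds. Moreover, there is a pants decomposition $\gamma$ of $\partial M$ such that $M\setminus\gamma$ has a complete hyperbolic metric of finite volume with totally geodesic boundary. One takes the convex core of a non-Fuchsian maximal cusp, see \cite{CCHS}.

Let $M^+$ be obtained by attaching 2-handles along $\gamma$. Let $O$ be the orbifold on $M^+$ in which the cocores have cone angle $2\pi/n$. The double of $O$ is an orbifold Dehn filling of the double of $M\setminus\gamma$. By Thurston's Dehn filling theorem \cite{Thu}, it is hyperbolic for large $n$, and the lengths of its singular geodesics tend to zero. By Mostow rigidity, the reflection of the double is realized by an isometry. Thus $O$ is a compact hyperbolic orbifold with totally geodesic boundary. We choose $n$ so large that the singular arcs have length less than $\log3$.

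\emph{Step 2: polyhedra.}
By Kojima \cite{Koj}, a compact hyperbolic 3-manifold with non-empty geodesic boundary has a canonical decomposition into truncated convex polyhedra, dual to the cut locus of the boundary. In the universal cover, two boundary planes are joined by an edge exactly when they are the only nearest boundary planes to some point. We apply this to a finite regular manifold cover of $O$. The decomposition is invariant under the deck group.

Three disjoint half-spaces in $\mathbb H^3$ cannot all have distance less than $\frac12\log3$ from one point. Indeed, they would subtend three disjoint spherical caps of radius greater than $\pi/3$. Applying this to the midpoints of the lifts of the singular arcs shows that those lifts are edges. Hence the polyhedra and their faces have trivial stabilizers, and the decomposition descends to $M^+$. We declare the singular arcs to be drilled and all other edges to be filled. Drilling recovers $M$.

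\emph{Step 3: angles.}
We follow Lackenby \cite{Lac}. Subdivide each polyhedron into tetrahedra without adding vertices. These are compact truncated hyperbolic tetrahedra. Their vertex triangles are hyperbolic, so the three dihedral angles at each vertex have sum less than $\pi$.

Two paired faces may now carry different triangulations. Connect these by a sequence of diagonal flips, and insert a \emph{flat} tetrahedron for each flip. It has angle $\pi$ on the old and the new diagonal, and angle $0$ on its other four edges. All new edges are filled. We obtain a presentation of $M$, with angles $\theta$ that sum to $2\pi$ around each filled edge. For $x\in\Omega$ this gives
\[
2\pi\,\Phi(x)=\sum_t\varphi_t(x),\qquad
\varphi_t(x)=\pi s_t(x)-\sum_{e\subset t}\theta_{t,e}\,x_e.
\]

\emph{Step 4: positivity.}
Fix $t$. Let $\sigma_1,\sigma_2,\sigma_3$ be the sums of $x$ over its three pairs of opposite edges, so that $s_t=\max_k\sigma_k$. Let $X_v$ be the sum of $x$ over the three edges at a vertex $v$. Put
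\[
n_v=\tfrac12(X_v-s_t),\qquad r_k=\tfrac12(s_t-\sigma_k).
\]
Clearly $r_k\geq0$. Each difference $X_v-\sigma_k$ is the slack in a triangle inequality, so $n_v\geq0$ as well. A direct calculation gives
\[
x_e=\sum_{v\in e}n_v+\sum_{k:\ e\text{ not in the $k$-th pair}}r_k,
\qquad s_t=\sum_vn_v+2\sum_kr_k.
\]
Let $\theta_v$ be the angle sum at $v$, and let $\Theta_k$ be the angle sum over the four edges outside the $k$-th pair. Then
\[
\varphi_t(x)=\sum_vn_v(\pi-\theta_v)+\sum_kr_k(2\pi-\Theta_k).
\]
We have $\theta_v\leq\pi$ and $\Theta_k\leq\frac12\sum_v\theta_v\leq2\pi$. Both inequalities are strict unless $t$ is flat. So $\Phi\geq0$ on $\Omega$.

If $\Phi(x)=0$, then $x$ vanishes on all edges of the non-flat tetrahedra. Every other edge is created by a flip, and lies in a face whose other two edges were present before that flip. By the triangle inequality and induction, $x=0$.
\end{proof}

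\subsection{Proof of the Main Theorem}
A positive presentation exists by Proposition~\ref{prop:positive}. Fix any one, and fix an integer $j$.

We claim that only finitely many colorings give a non-zero contribution in quantum degrees $\leq j$ in Proposition~\ref{prop:estimate}. The vector $x(\lambda)$ of such a coloring has $\Phi(x(\lambda))\leq j+C$ and satisfies the triangle inequalities up to $C$. If these vectors were unbounded, a subsequence of the rescaled vectors would converge to a non-zero point of $\Omega$ with $\Phi\leq0$. This contradicts positivity. So they are bounded. Since each $|\lambda_e|$ is fixed by $\alpha$, the claim follows.

Each contribution is tame, so $\B(M,w;\alpha)$ is tame. This proves (1). The claim also shows that the state sum converges. By Proposition~\ref{prop:estimate}(2) and additivity of $\chi$, it equals the Euler characteristic of $\B(M,w;\alpha)$. This proves (2).

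For (3), let $w=\emptyset$ and $\alpha=0$, so that $C=0$ and only colorings with $x(\lambda)\in\Omega$ contribute. By compactness there is $\varepsilon>0$ with $\Phi(x)\geq\frac{\varepsilon}{2}\max_ex_e$ on $\Omega$. The presentation, and hence $\varepsilon$, can be chosen independently of $N$. A non-zero dominant weight $\mu$ with $|\mu|=0$ satisfies
\[
\wt\mu\geq(N-1)(\mu_1-\mu_N)\geq2(N-1).
\]
So every non-zero coloring contributes only in degrees $\geq\varepsilon(N-1)$.

For the zero coloring, $\K(\emptyset)$ is the category of finite-dimensional graded vector spaces. Hence $K_0=\B(H,\emptyset)\simeq\C$. Likewise the empty foam induces a quasi-isomorphism $\nabla_0(\emptyset)\simeq\Disk(\emptyset)$, so $T_0=\C$. This contribution is spanned by the empty foam. \qed

\end{document}
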